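\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\ep}{\epsilon}
\newcommand{\EX}{\mathcal{E}}
\newcommand{\DS}{\mathcal{D}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\mmm}{\widetilde{\mathcal W}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\law}{\operatorname{Law}}

\begin{document}
\title[Large deviations for exchangeable graphs and arrays]{The large deviation principle for exchangeable random graphs and arrays}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Which dense random graphs obey a large deviation principle? Chatterjee and Varadhan proved one at speed $n^2$ for $G(n,p)$. Greb\'ik and Pikhurko extended it to samples from a step graphon and left the case of a general graphon open. This paper proves the principle for every graphon, and for every exchangeable random graph. More generally, every exchangeable array of order $r$ over a compact alphabet, such as an $r$-uniform hypergraph, obeys a large deviation principle at each of the speeds $n,n^2,\ldots,n^r$. Each rate function is the minimum of an entropy integral. The main tool is a finite form of the Aldous--Hoover theorem that keeps track of entropy. As an application, we find the tails of subgraph counts in all these models.
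\end{abstract}
\maketitle

\section{Introduction}
\subsection{Exchangeable random graphs}
A graphon is a symmetric measurable function $W:[0,1]^2\to[0,1]$. The random graph $G(n,W)$ is obtained by drawing independent uniform points $x_1,\ldots,x_n\in[0,1]$ and joining each pair $i,j$ independently with probability $W(x_i,x_j)$. The constant graphon gives $G(n,p)$. If $W$ is itself allowed to be random, one obtains every random graph on $\nn$ that is exchangeable, meaning that its law does not depend on the labeling of the vertices \cite{aldous,hoover,dj}.

Chatterjee and Varadhan \cite{cv} proved a large deviation principle (LDP) at speed $n^2$ for $G(n,p)$ in the cut metric. Borgs, Chayes, Gaudio, Petti and Sen \cite{bcgps} extended it to block models. The closest work to the present one is that of Greb\'ik and Pikhurko \cite{gp}, who settled the large deviations of $G(n,W)$ at all speeds except those of order $n^2$. At speed $n^2$ they treated step graphons, and also degenerate cases such as $\{0,1\}$-valued $W$, where the rate is always $0$ or $\infty$. The general case remained open.

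The theorem of \cite{cv} has also been extended to other structures with independent entries. Dionigi and Zucal \cite{dz} treat i.i.d.\ edge weights in a compact space. For the Erd\H{o}s--R\'enyi hypergraph, Lubetzky and Zhao \cite{lz} work in a topology that controls linear subhypergraphs, and Cook, Dembo and Pham \cite{cdp} give quantitative bounds that apply to all subhypergraphs. For exchangeable sequences, the extension of Sanov's theorem goes back to Dinwoodie and Zabell \cite{dinz}; see also Wu \cite{wu}.

This paper proves that exchangeability is the only hypothesis needed, for arrays of any order and at all the relevant speeds. The results concern samples from one infinite exchangeable array. They do not cover sparse models, or the models with deterministic labels $x_i$ studied in \cite{ds,markering}.

\subsection{Graphons and the result for graphs}
Write
\[
d_\square(U,V)=\sup_{S,T\subseteq[0,1]}\Big|\int_{S\times T}(U-V)\Big|,\qquad
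\delta_\square(U,V)=\inf_\sigma d_\square(U,V^\sigma),
\]
where $\sigma$ ranges over measure preserving bijections and $V^\sigma(x,y)=V(\sigma x,\sigma y)$. Let $\widetilde U$ be the class of graphons at $\delta_\square$-distance zero from $U$. These classes form a compact metric space $\mmm$. A finite graph is viewed as a point of $\mmm$ through the step function of its adjacency matrix. An exchangeable random graph is obtained by sampling from a random point of $\mmm$, whose law $\pi$ is called the mixing measure.

For a probability measure $\mu$ on $[0,1]$ with quantile function $F^{-1}$, put $W_\mu(x,y)=W(F^{-1}(x),F^{-1}(y))$. Sampling from $W_\mu$ amounts to drawing the points $x_i$ from $\mu$. Let
\begin{equation}\label{Rdef}
\RR=\text{closure in $\mmm$ of }\{\widetilde{W_\mu}:\ \widetilde W\in\supp\pi,\ \mu\text{ absolutely continuous}\}.
\end{equation}
For $G(n,W)$, where $\pi$ is a point mass, this is the set $\mathbf{RN}(W)$ of \cite{gp}. Finally, let
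\[
h(u\,|\,v)=u\log\frac uv+(1-u)\log\frac{1-u}{1-v}\in[0,\infty].
\]

\begin{thm}\label{graphs}
Let $G_n$ be the restriction to $[n]=\{1,\ldots,n\}$ of any exchangeable random graph; for example, $G_n=G(n,W)$ for any graphon $W$. Then $G_n$ obeys an LDP on $(\mmm,\delta_\square)$ with speed $n^2$ and rate function
\begin{equation}\label{graphrate}
I(\widetilde U)=\min\Big\{\frac12\iint h\big(U'(x,y)\,|\,V(x,y)\big)\,dx\,dy:\ U'\in\widetilde U,\ \widetilde V\in\RR\Big\}.
\end{equation}
\end{thm}

Here and below, an LDP for random points $L_n$ with speed $s_n$ and rate function $I$ means that $I$ is lower semicontinuous and that, for closed $F$ and open $O$,
\[
\limsup_{n\to\infty}\frac{\log\pp(L_n\in F)}{s_n}\le-\inf_FI,\qquad
\liminf_{n\to\infty}\frac{\log\pp(L_n\in O)}{s_n}\ge-\inf_OI.
\]

If $W\equiv p$, then $\RR=\{p\}$ and Theorem \ref{graphs} is the main theorem of \cite{cv}. If $W$ is a step graphon, then $\RR$ is obtained by resizing the steps, as in \cite{gp}. The general case is not a limit of these, because $I$ is discontinuous in $W$. Indeed, alter any $W$ on a small square $[0,\eta]^2$ so that it contains a scaled copy of every finite graph. Then $\RR=\mmm$ and $I\equiv0$.

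Theorem \ref{graphs} will be deduced from a result about arrays, Theorem \ref{main}. The rest of this section describes its setting.

\subsection{Exchangeable arrays}
Fix an integer $r\ge1$ and a compact metric space $A$. An array of order $r$ on a set of vertices assigns a value $x_\bi\in A$ to each $r$-tuple $\bi$ of distinct vertices. A random array is \emph{exchangeable} if its law is invariant under finite permutations of the vertices. It is \emph{dissociated} if, in addition, its restrictions to disjoint sets of vertices are independent. Let $\EX$ and $\DS$ be the sets of exchangeable and of dissociated laws of arrays on $\nn$. Both are compact in the weak topology. The marginal of $P\in\EX$ on $[n]$ is denoted by $P_n$.

Choose continuous $[0,1]$-valued functions $\psi_1,\psi_2,\ldots$ of the array, each depending on finitely many entries, whose span is dense in the continuous functions. The metric
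\[
d(Q,R)=\sum_{i\ge1}2^{-i}|Q(\psi_i)-R(\psi_i)|
\]
induces the topology of $\EX$ and is convex in each argument. Open balls in $\DS$ are written $B(Q,\ep)$. For each $\eta>0$ there is an $m=m(\eta)\ge r$ such that
\begin{equation}\label{metric}
d(Q,R)\le\eta+\|Q_m-R_m\|\qquad(Q,R\in\EX),
\end{equation}
where $\|\cdot\|$ is the total variation distance.

Let $x$ be an array on $[n]$, and let $\gamma(1),\gamma(2),\ldots$ be independent and uniform in $[n]$. The \emph{empirical law} $L(x)\in\DS$ is the law of the array $(x_{\gamma(i_1),\ldots,\gamma(i_r)})$ on $\nn$, where entries with a repeated index receive a fixed value $a_0\in A$. It is continuous in $x$ and unchanged by relabeling. For $r=1$ it encodes the empirical measure, and for graphs it encodes the subgraph densities. If $X$ is an exchangeable array on $[n]$ and $m\le n$, then conditioning on $\gamma$ being injective on $[m]$ gives
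\begin{equation}\label{replace}
\|(\ee L(X))_m-\law(X|_{[m]})\|\le m^2/n.
\end{equation}
For an array $X$ on $\nn$, write $L_n=L(X|_{[n]})$. The following standard fact will be used several times.

\begin{lmm}\label{extreme}
For $Q\in\DS$ and $\ep>0$ there is a $\delta>0$ such that every random element $\mathbf Q$ of $\DS$ with $d(\ee\mathbf Q,Q)\le\delta$ satisfies $\pp(d(\mathbf Q,Q)<\ep)\ge1-\ep$.
\end{lmm}
\begin{proof}
Let $\psi_i'$ be a copy of $\psi_i$ on a disjoint set of vertices, and put $R=\ee\mathbf Q$. Since $\mathbf Q$ is dissociated,
\[
\ee\big(\mathbf Q(\psi_i)-Q(\psi_i)\big)^2=R(\psi_i\psi_i')-2R(\psi_i)Q(\psi_i)+Q(\psi_i)^2.
\]
The right side is continuous in $R$ and vanishes at $R=Q$. So $\ee\, d(\mathbf Q,Q)\to0$ as $R\to Q$.
\end{proof}

Together with \eqref{replace}, this gives the law of large numbers: under $Q\in\DS$, $L_n\to Q$ in probability.

\subsection{The Aldous--Hoover theorem}
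Let $(\xi_S)$ be independent uniform variables in $[0,1)$, indexed by the finite sets $S\subset\nn$. Call $|S|$ the \emph{level} of $\xi_S$. For a tuple $\bi=(i_1,\ldots,i_j)$ of distinct vertices, put
\[
\xi_\bi=\big(\xi_{\{i_a:\,a\in S\}}\big)_{\emptyset\ne S\subseteq[j]}\in\Omega_j:=[0,1)^{2^j-1}.
\]
The coordinate with $S=[j]$ is the \emph{top coordinate} of $\Omega_j$.

\begin{thm}[{\cite{aldous,hoover}; see \cite[Theorem 7.22 and Lemma 7.35]{kallenberg}}]\label{ah}
Every exchangeable array on $\nn$ with values in a Polish space has the law of $(f(\xi_\emptyset,\xi_\bi))_\bi$ for some Borel function $f$. The array is dissociated if and only if $f$ can be chosen not to depend on $\xi_\emptyset$. The same holds jointly for finitely many arrays of different orders.
\end{thm}

Given $\xi_\emptyset$, the array has a dissociated law, and $L_n$ converges in probability to this random element of $\DS$. Its distribution $\pi$ is the \emph{mixing measure} of the array.

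\section{The main result}
\subsection{The rate function}
Fix $P\in\EX$. A sample on $n$ vertices involves about $n^k/k!$ variables of level $k$. So at speed $n^k$ one expects that the lower levels can be changed for free, that level $k$ can be changed at the price of entropy, and that the higher levels cannot be changed. Two definitions make this precise.

First, write $P'\preceq_kP$ if there is a constant $C$ such that
\[
P'_N\le e^{CN^{k-1}}P_N\quad\text{as measures, for all }N.
\]
This relation is transitive. For $1\le k\le r+1$, let
\[
\ZZ_k=\DS\cap\overline{\{P'\in\EX:\ P'\preceq_kP\}}.
\]
These sets are compact and increase with $k$. Theorem \ref{main}(c) will give a recursion that computes them.

\begin{lmm}\label{free}
\textup{(a)} If $\mathbf R$ is a random element of $\DS$ and $\ee\mathbf R\preceq_kP$, then $\mathbf R\in\ZZ_k$ almost surely.

\textup{(b)} If $Q\in\ZZ_k$ and $\ep>0$, there is a $C$ such that $P(L_n\in B(Q,\ep))\ge e^{-Cn^{k-1}}$ for all large $n$.
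\end{lmm}
\begin{proof}
(a) Let $R$ be in the support of the law of $\mathbf R$. The law $\ee[\mathbf R\mid d(\mathbf R,R)<\eta]$ is at most a constant multiple of $\ee\mathbf R$, and lies within $\eta$ of $R$. Since $\eta>0$ is arbitrary, $R\in\ZZ_k$.

(b) Take $P'\preceq_kP$ sufficiently close to $Q$. By \eqref{replace} and Lemma \ref{extreme}, $P'(L_n\in B(Q,\ep))\ge1/2$ for large $n$.
\end{proof}

Second, let $1\le k\le r$. A \emph{$k$-tilt} is a pair $\tau=(f,g)$ of Borel functions $f:\Omega_r\to A$ and $g:\Omega_k\to[0,\infty)$ with two properties:
\begin{enumerate}[(i)]
\item $g$ is symmetric, in the sense that $g(\xi_\bi)$ does not depend on the order of the entries of $\bi$. We write it as $g_J$, where $J$ is the set of entries.
\item The integral of $g$ over its top coordinate equals $1$ almost everywhere.
\end{enumerate}
Let $R^\tau$ be the law of $(f(\xi_\bi))_\bi$. Let $Q^\tau$ be the law of the same array when, for each $N$, the variables $(\xi_S)_{S\subseteq[N]}$ are given the joint density $\prod_{J\subseteq[N],\,|J|=k}g_J$. In other words, each variable of level $k$ is drawn with conditional density $g$ given the variables below it. Both laws are dissociated. The \emph{cost} of $\tau$ is
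\[
C(\tau)=\frac1{k!}\int_{\Omega_k}g\log g\ \ge0.
\]
Relative entropy $D(\cdot\|\cdot)$ does not increase under maps, so
\begin{equation}\label{costbound}
D(Q^\tau_N\|R^\tau_N)\le\binom Nk\int g\log g\le C(\tau)N^k.
\end{equation}
The rate function at speed $n^k$ is
\begin{equation}\label{rate}
I_k(Q)=\inf\{C(\tau):\ \tau\text{ a $k$-tilt},\ Q^\tau=Q,\ R^\tau\in\ZZ_k\},\qquad Q\in\DS.
\end{equation}

\begin{lmm}\label{lsc}
The function $I_k$ is lower semicontinuous, and the infimum in \eqref{rate} is attained when it is finite. Moreover $\{I_k=0\}=\ZZ_k$.
\end{lmm}
\begin{proof}
Let $\tau_j=(f^j,g^j)$ be $k$-tilts with $Q^{\tau_j}\to Q$, $R^{\tau_j}\to R$ and $C(\tau_j)\to c<\infty$. We show that some $k$-tilt $\tau$ has $Q^\tau=Q$, $R^\tau=R$ and $C(\tau)\le c$. As $\ZZ_k$ is compact, this gives the first two assertions. The third then follows from Theorem \ref{ah}, since $C(\tau)=0$ exactly when $g=1$ a.e.

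Since $\ee g^j_J=1$, the pairs of arrays $\big((f^j(\xi_\bi))_\bi,(g^j_J)_J\big)$ are tight. Pass to a subsequence that converges in law. The limit is jointly exchangeable and dissociated, so by Theorem \ref{ah} it is represented by a pair of functions $(f,g)$. The function $g$ is symmetric almost everywhere, and we symmetrize it. The array $(f(\xi_\bi))$ has law $R$. Since $x\log x$ is continuous and bounded below, $\int g\log g\le k!\,c$.

For a finite family $\mathcal J$ of distinct $k$-sets, the product $\Pi_j=\prod_{J\in\mathcal J}g^j_J$ satisfies
\[
\ee\,\Pi_j=1,\qquad \ee\,\Pi_j\log\Pi_j=|\mathcal J|\,k!\,C(\tau_j).
\]
So these products are uniformly integrable, and in the limit
\begin{equation}\label{limitid}
\ee\prod_{J\in\mathcal J}g_J=1,\qquad
\ee\Big[\psi\big((f(\xi_\bi))_\bi\big)\prod_{J\subseteq[N],\,|J|=k}g_J\Big]=Q(\psi)
\end{equation}
for every continuous function $\psi$ of the entries on $[N]$. It remains only to check that the integral $\bar g$ of $g$ over its top coordinate equals $1$. This is the usual box norm argument (compare \cite{gowers}).

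Put $F=\bar g-1$. For $a\in[k]$, let $b_a:\Omega_k\to[-1,1]$ be a Borel function that depends only on the coordinates $S\not\ni a$. Take $2k$ distinct vertices $1,\ldots,k,1',\ldots,k'$. Let $\mathcal O_i$ be the set of $2^i$ tuples obtained from $(1,\ldots,k)$ by priming some of the first $i$ entries, and set
\[
O_i=\ee\prod_{\bi\in\mathcal O_i}(Fb_{i+1}\cdots b_k)(\xi_\bi),\qquad 0\le i\le k.
\]
The first identity in \eqref{limitid} also holds with $\bar g$ in place of $g$. Hence these products are integrable, and expanding $O_k$ gives $O_k=0$.

Let $i<k$, and condition on all $\xi_S$ for which $S$ contains neither $i+1$ nor $(i+1)'$. This fixes the factors $b_{i+1}(\xi_\bi)$ in $O_i$. Let $\Gamma$ be the product of the remaining factors, and $\Gamma'$ its copy with $i+1$ replaced by $(i+1)'$. These two are conditionally i.i.d., so the Cauchy--Schwarz inequality gives $O_i^2\le\ee\,\Gamma\Gamma'=O_{i+1}$. Therefore $O_0=0$. The products $b_1\cdots b_k$ include the indicators of all boxes in the coordinates other than the top one, and so $F=0$ a.e.
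\end{proof}

\subsection{The large deviation principle}
\begin{thm}\label{main}
Let $P$ be the law of any exchangeable array of order $r$ with values in a compact metric space, and let $\pi$ be its mixing measure.
\begin{enumerate}[\upshape(a)]
\item For each $k\in\{1,\ldots,r\}$, the empirical law $L_n$ obeys an LDP on $\DS$ with speed $n^k$ and rate function $I_k$.
\item Let $1\le k\le r+1$ and $s_n/n^{k-1}\to\infty$. If $k\le r$, suppose also that $s_n/n^k\to0$. Then $L_n$ obeys an LDP with speed $s_n$ whose rate function is $0$ on $\ZZ_k$ and $\infty$ elsewhere. If $F$ is closed and disjoint from $\ZZ_{r+1}$, then $P(L_n\in F)=0$ for all large $n$.
\item $\ZZ_1=\supp\pi$, and $\ZZ_{k+1}$ is the closure of $\{I_k<\infty\}$ for $1\le k\le r$.
\item For $1\le k\le r$ and $Q\in\DS$,
\[
I_k(Q)=\min_{R\in\ZZ_k}\ \liminf_{n\to\infty}\frac{D(Q_n\|R_n)}{n^k}.
\]
\end{enumerate}
\end{thm}

The list of speeds is complete: any $s_n\to\infty$ has a subsequence that is either asymptotic to a multiple of a speed in (a) or of the kind in (b). By (c), all the rate functions depend on $P$ only through $\supp\pi$.

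\subsection{From finite arrays to infinite ones}
Both bounds in Theorem \ref{main} come from the next proposition. It says that a finite sample, conditioned on a rare event, can be imitated by an infinite tilted array whose cost is essentially no greater than that of the event. The lower bound will rely on the fact that $n_0$ does not depend on $P$. A \emph{random tilt} is a tilt depending on a random parameter in such a way that $Q^\tau$, $R^\tau$ and $C(\tau)$ are measurable.

\begin{prop}\label{key}
Let $1\le k\le r$ and $c,\ep>0$. There is an $n_0$ such that the following holds for all $P\in\EX$, $n\ge n_0$ and Borel sets $B\subseteq\DS$. If $P(L_n\in B)\ge e^{-cn^k}$, then there is a random $k$-tilt $\tau$ with
\[
d\big(\ee Q^\tau,\ \ee_P[L_n\mid L_n\in B]\big)\le\ep,\qquad \ee C(\tau)\le c+\ep,\qquad \ee R^\tau\preceq_kP.
\]
If only $P(L_n\in B)>0$ is assumed, there is a $P'\in\EX$ with $P'\preceq_{r+1}P$ that lies within $\ep$ of $\ee_P[L_n\mid L_n\in B]$.
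\end{prop}

The proof reveals the variables attached to a few vertices in order to make the others nearly independent. This device is known as pinning or correlation rounding \cite{montanari,rt}. It has been used for mean field bounds \cite{jkr} and for finite de Finetti theorems \cite{bgk}, and an infinite version appears in proofs of Theorem \ref{ah} \cite{austin}. Passing to an infinite array by sampling with replacement goes back to \cite{df}. What matters here is that the estimates use the entropy \emph{deficit} of a single level. They are therefore insensitive to the size of the alphabet and to the behavior of the lower levels.

\begin{proof}
Put $\eta=\ep/5$ and take $m=m(\eta)$ from \eqref{metric}. Choose an integer $\ell$ with $k!(c+\ep)/\ell\le2^{-m}\eta^2$. Choose $n_0$ so that for $n\ge n_0$ we have $n-\ell m\ge\max(m,m^2/\eta)$ and
\begin{equation}\label{n0}
\frac{cn^k}{\binom{n-\ell m}{k}}\le k!(c+\ep),\qquad
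\frac{cn^k}{\binom{n-\ell m}{j}}\le2^{-m}\eta^2\quad(k<j\le r).
\end{equation}
Represent $P$ by a function $f$ as in Theorem \ref{ah}. Throughout the proof, variables are indexed by sets of size at most $r$, including the empty set.

\smallskip\noindent\emph{Step 1: discretization.}
Let $\lambda$ be the uniform law of $(\xi_S)_{S\subseteq[n]}$, and let $\nu$ be $\lambda$ conditioned on $L_n\in B$. Then $\nu$ is invariant under permutations of $[n]$, and $D(\nu\|\lambda)\le cn^k$. For an integer $q$, let $Y_S=\lfloor q\xi_S\rfloor\in\Sigma:=\{0,\ldots,q-1\}$, where $\xi$ has law $\nu$. Let $(u_S)$ be fresh independent uniform variables in $[0,1)$. The density of $((Y_S+u_S)/q)_{S\subseteq[n]}$ is the average of $d\nu/d\lambda$ over cubes of side $1/q$. These averages converge in $L^1$, so we can fix $q$ with
\begin{equation}\label{disc}
\big\|\law\big(((Y_S+u_S)/q)_{S\subseteq[n]}\big)-\nu\big\|\le\eta.
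\end{equation}
The number $q$ may depend on $P$, $n$ and $B$. The family $Y$ is permutation invariant, and its relative entropy with respect to the uniform law is at most $cn^k$. Let $H$ denote Shannon entropy. For any ordering of the index sets, the chain rule gives
\begin{equation}\label{chain}
\sum_{S}\big(\log q-H(Y_S\mid Y_{S'}:S'\text{ precedes }S)\big)\le cn^k,
\end{equation}
and every term is nonnegative.

\smallskip\noindent\emph{Step 2: choice of the revealed vertices.}
For disjoint $S,T\subseteq[n]$ with $|S|=j$ and $|T|=t$, put
\[
\Delta_j(t)=\log q-H\big(Y_S\mid Y_{S'}:\ S'\subseteq S\cup T,\ |S'|\le j,\ S'\ne S\big).
\]
By symmetry this depends only on $j$ and $t$. It is nonnegative and nondecreasing in $t$. Given $T$, order the index sets by size, and among the $j$-sets place those that meet $T$ first. If $S$ is a $j$-set disjoint from $T$, all the sets $S'$ in the last display then precede $S$. So \eqref{chain} gives $\binom{n-t}{j}\Delta_j(t)\le cn^k$. By \eqref{n0},
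\begin{equation}\label{deficit}
\Delta_k(\ell m)\le k!(c+\ep),\qquad \Delta_j(\ell m)\le2^{-m}\eta^2\quad(k<j\le r).
\end{equation}
By the pigeonhole principle, some $t\in\{0,m,\ldots,(\ell-1)m\}$ satisfies
\begin{equation}\label{pigeon}
\Delta_k(t+m)-\Delta_k(t)\le2^{-m}\eta^2.
\end{equation}
Fix this $t$, and put $n'=n-t$ and $T=[n]\setminus[n']$.

\smallskip\noindent\emph{Step 3: approximate independence.}
For $M\subseteq[n']$ define
\[
\omega_M=\big(Y_S:\ S\subseteq M\cup T,\ |S|\le k,\ |S\setminus T|<k\big),\qquad \omega=\omega_{[n']}.
\]
For a $k$-set $J\subseteq[n']$, let $\kappa_J$ be the conditional law of $Y_J$ given $\omega_J$. It is a probability measure on $\Sigma$ determined by $\omega$. The family $\omega_J$ is exactly the one conditioned on in the definition of $\Delta_k(t)$, so
\begin{equation}\label{kappa}
\ee H(\kappa_J)=H(Y_J\mid\omega_J)=\log q-\Delta_k(t).
\end{equation}
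Define $(Y'_S)_{S\subseteq[n']}$ as follows. If $|S|<k$, let $Y'_S=Y_S$. Given $\omega$, let the other entries be independent, with law $\kappa_S$ if $|S|=k$ and uniform if $|S|>k$. We claim that for each $m$-set $M\subseteq[n']$,
\begin{equation}\label{pin}
\|\law(Y|_M)-\law(Y'|_M)\|\le\eta.
\end{equation}
Indeed, $\omega_M$ determines $\kappa_J$ for all $J\subseteq M$. So the relative entropy of the law of $(\omega_M,Y|_M)$ with respect to that of $(\omega_M,Y'|_M)$ is
\[
\sum_{\substack{J\subseteq M\\|J|=k}}H(Y_J\mid\omega_J)+\sum_{\substack{S\subseteq M\\|S|>k}}\log q
-H\big((Y_S)_{S\subseteq M,\,|S|\ge k}\mid\omega_M\big).
\]
Expand the last entropy by the chain rule, in order of size. The term of $S$ is conditioned only on variables $Y_{S'}$ with $S'\subseteq M\cup T$, $|S'|\le|S|$ and $S'\ne S$. It is therefore at least $\log q-\Delta_{|S|}(t+m)$. By \eqref{deficit}, \eqref{pigeon} and \eqref{kappa}, the relative entropy is at most
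\[
\binom mk\big(\Delta_k(t+m)-\Delta_k(t)\big)+\sum_{k<j\le r}\binom mj\Delta_j(t+m)\le\eta^2.
\]
Pinsker's inequality gives \eqref{pin}.

\smallskip\noindent\emph{Step 4: the tilt.}
The random parameter is $\theta=(\omega,u_\emptyset)$. Take a new family $(\xi_S)_{\emptyset\ne S\subset\nn}$, independent of $\theta$. From each $\xi_S$ extract independent uniform variables $v_S\in\Sigma$ and $u_S\in[0,1)$. When $S=\{i\}$, extract also an independent uniform $\gamma(i)\in[n']$. Put
\[
Y^*_S=\begin{cases}Y_{\gamma(S)}&\text{if $|S|<k$ and $\gamma$ is injective on $S$,}\\ v_S&\text{otherwise.}\end{cases}
\]
In particular $Y^*_\emptyset=Y_\emptyset$. Apply $f$ to the variables $(Y^*_S+u_S)/q$. For fixed $\theta$, the resulting array has the form $(f_\theta(\xi_\bi))_\bi$ with $f_\theta:\Omega_r\to A$ Borel. For a $k$-set $J\subset\nn$, put
\[
(g_\theta)_J=\begin{cases}q\,\kappa_{\gamma(J)}(v_J)&\text{if $\gamma$ is injective on $J$,}\\1&\text{otherwise.}\end{cases}
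\]
Its average over $v_J$ is $1$, so $\tau=(f_\theta,g_\theta)$ is a random $k$-tilt. The only effect of tilting is that, given $\theta$ and $\gamma$, the variable $v_J$ has law $\kappa_{\gamma(J)}$ whenever $\gamma$ is injective on $J$. We check the three properties, beginning with the cost.

By \eqref{kappa} and \eqref{deficit}, $\ee C(\tau)\le\Delta_k(t)/k!\le c+\ep$.

Next, average over $\theta$ without tilting. The variables $Y^*_S$ with $|S|\ge k$ are then uniform, independent of each other, and independent of the rest. At most $kN^{k-1}$ subsets of $[N]$ have size less than $k$. So the density of $((Y^*_S+u_S)/q)_{S\subseteq[N]}$ is at most $q^{kN^{k-1}}$. Applying $f$ gives $\ee R^\tau\preceq_kP$.

Finally, tilt and average over $\theta$. Except with probability $m^2/n'\le\eta$, the map $\gamma$ is injective on $[m]$. Given such a $\gamma$, the family $Y^*|_{[m]}$ has the law of $(Y'_{\gamma(S)})_{S\subseteq[m]}$. By \eqref{pin} and the symmetry of $Y$,
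\[
\|\law(Y^*|_{[m]})-\law(Y|_{[m]})\|\le2\eta.
\]
Add the variables $u_S$, divide by $q$ and apply $f$. By \eqref{disc}, $(\ee Q^\tau)_m$ is within $3\eta$ of the law of $X|_{[m]}$ under $P(\cdot\mid L_n\in B)$. By \eqref{replace} and \eqref{metric}, $\ee Q^\tau$ is within $5\eta=\ep$ of $\ee_P[L_n\mid L_n\in B]$.

For the last assertion of the proposition, choose $q$ as in \eqref{disc}, omit Steps 2 and 3, and define $Y^*$ with $n'=n$ and with $r+1$ in place of $k$. Let $P'$ be the law of the resulting array. If $\gamma$ is injective on $[m]$, then $Y^*|_{[m]}$ has exactly the law of $Y|_{[m]}$. So the two preceding paragraphs apply to $P'$, with no tilting and no entropy bound.
\end{proof}

We use the proposition in the following form.

\begin{lmm}\label{select}
Let $1\le k\le r$, $Q\in\DS$, $0<c<c'$ and $\ep>0$. There are $\delta>0$ and $n_0$ with the following property. If $P\in\EX$ and $P(L_n\in B(Q,\delta))\ge e^{-cn^k}$ for some $n\ge n_0$, then there is a random $k$-tilt $\tau$ such that $\ee R^\tau\preceq_kP$ and the event
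\begin{equation}\label{good}
\{d(Q^\tau,Q)<\ep,\ C(\tau)<c'\}
\end{equation}
has positive probability.
\end{lmm}
\begin{proof}
Decrease $\ep$ so that $(1-\ep)c'>c+\ep$. Choose $\delta\le\ep$ so that Lemma \ref{extreme} holds with $2\delta$, and apply Proposition \ref{key} with $\delta$ in place of $\ep$. By convexity $d(\ee Q^\tau,Q)\le2\delta$, so $d(Q^\tau,Q)<\ep$ with probability at least $1-\ep$. If \eqref{good} were null, we would have $\ee C(\tau)\ge(1-\ep)c'>c+\delta$, which is false.
\end{proof}

\subsection{Proof of the upper bound in Theorem \ref{main}(a)}
Let $F$ be closed, and let $0<c<c'<\inf_FI_k$. Take $Q\in F$. By Lemma \ref{lsc}, $I_k>c'$ on some ball $B(Q,\ep)$. Take $\delta$ and $n_0$ from Lemma \ref{select}. Suppose that $P(L_n\in B(Q,\delta))\ge e^{-cn^k}$ for some $n\ge n_0$. The resulting random tilt has $R^\tau\in\ZZ_k$ almost surely, by Lemma \ref{free}(a). On the event \eqref{good} we then have $Q^\tau\in B(Q,\ep)$ and $I_k(Q^\tau)<c'$, a contradiction. Hence
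\[
P(L_n\in B(Q,\delta))<e^{-cn^k}\qquad(n\ge n_0).
\]
Finitely many such balls cover $F$, and the upper bound follows. \qed

\subsection{Proof of the lower bound in Theorem \ref{main}(a)}
For probability measures $\alpha,\beta$ and an event $E$ with $\alpha(E)>0$, the partition $\{E,E^c\}$ gives $D(\alpha\|\beta)\ge-\alpha(E)\log\beta(E)-\log2$. By the law of large numbers, if $Q,R\in\DS$ and $B$ is a neighborhood of $Q$, then
\begin{equation}\label{change}
\log R(L_n\in B)\ge-(1+o(1))\big(D(Q_n\|R_n)+\log2\big).
\end{equation}

Now let $Q\in\DS$ and $R\in\ZZ_k$, and suppose that $\liminf_nn^{-k}D(Q_n\|R_n)<c<c'$. We claim that for every $\ep>0$,
\begin{equation}\label{lowerclaim}
\liminf_{N\to\infty}N^{-k}\log P(L_N\in B(Q,\ep))\ge-c'.
\end{equation}
By \eqref{costbound} and \eqref{rate}, this implies the lower bound.

Take $\delta$ and $n_0$ from Lemma \ref{select}. By \eqref{change} we can fix one $n\ge n_0$ with $R(L_n\in B(Q,\delta))>e^{-cn^k}$. This event is open, so its probability is a lower semicontinuous function of the law. Since $R\in\ZZ_k$, some $P'\in\EX$ with $P'\preceq_kP$ satisfies the same inequality for the same $n$.

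Apply Lemma \ref{select} to $P'$. This gives a random tilt with $\ee R^\tau\preceq_kP'\preceq_kP$. On the event \eqref{good}, the ball $B(Q,\ep)$ is a neighborhood of $Q^\tau$, so \eqref{costbound} and \eqref{change} give
\[
e^{c'N^k}R^\tau(L_N\in B(Q,\ep))\to\infty\qquad(N\to\infty).
\]
By Fatou's lemma the same holds with $\ee R^\tau$ in place of $R^\tau$. Therefore, for some constant $C$ and all large $N$,
\[
P(L_N\in B(Q,\ep))\ge e^{-CN^{k-1}}(\ee R^\tau)(L_N\in B(Q,\ep))\ge e^{-CN^{k-1}-c'N^k}.
\]
This proves \eqref{lowerclaim}. \qed

\subsection{Proof of the remaining parts of Theorem \ref{main}}
(b) The lower bound is Lemma \ref{free}(b). For the upper bound, let $F$ be closed and disjoint from $\ZZ_k$. If $k\le r$, then $\inf_FI_k>0$ by Lemma \ref{lsc}, and (a) suffices. Let $k=r+1$. If each ball about a point $Q$ contains $L_n$ with positive probability for infinitely many $n$, the last assertion of Proposition \ref{key} shows that $Q\in\ZZ_{r+1}$. So each $Q\in F$ has a ball whose probability is eventually zero, and finitely many of these cover $F$.

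(c) Since $P$ is the mean of $\pi$, Lemma \ref{free}(a) gives $\supp\pi\subseteq\ZZ_1$. Conversely, the law of $L_n$ converges weakly to $\pi$. So by Lemma \ref{free}(b), every closed ball of positive radius about a point of $\ZZ_1$ has positive $\pi$-measure.

If $Q\in\ZZ_{k+1}$, every ball about $Q$ has probability at least $e^{-O(n^k)}$ by Lemma \ref{free}(b). By the upper bound in (a), its closure meets $\{I_k<\infty\}$. Conversely, if $I_k(Q)<\infty$, every ball about $Q$ has probability at least $e^{-O(n^k)}$ by the lower bound in (a). Part (b) with $s_n=n^{k+1/2}$ then shows that $Q\in\ZZ_{k+1}$.

(d) By \eqref{lowerclaim}, the upper bound and lower semicontinuity, $I_k(Q)$ is at most $\liminf n^{-k}D(Q_n\|R_n)$ for each $R\in\ZZ_k$. If $I_k(Q)<\infty$, equality holds for $R=R^\tau$ with $\tau$ optimal in \eqref{rate}, by \eqref{costbound}. \qed

\section{Conditional distributions}
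As in \cite[Section 3]{cv}, the LDP determines the shape of the array under a rare event.

\begin{thm}
Let $1\le k\le r$, and let $F\subseteq\DS$ be a closed set whose interior $F^o$ satisfies $\inf_{F^o}I_k=\inf_FI_k<\infty$. The set $F^*$ of minimizers of $I_k$ on $F$ is nonempty and compact. For each $\ep>0$ there is a $c>0$ such that, for all large $n$,
\[
P\big(d(L_n,F^*)\ge\ep\mid L_n\in F\big)\le e^{-cn^k}.
\]
\end{thm}
\begin{proof}
The first assertion follows from Lemma \ref{lsc} and compactness. The set $F_\ep=\{Q\in F:d(Q,F^*)\ge\ep\}$ is compact and contains no minimizer, so $\inf_{F_\ep}I_k>\inf_FI_k$. Divide the upper bound for $F_\ep$ by the lower bound for $F^o$.
\end{proof}

\section{Application to graphs and hypergraphs}
\subsection{The rate function at the highest speed}
Take $r\ge2$, $A=\{0,1\}$ and $a_0=0$. An $r$-uniform hypergraph is an array that is symmetric in its indices. The laws in $\DS$ carried by hypergraphs form a closed set, on which convergence means convergence of all subhypergraph densities. This is the space of hypergraph limits of Elek and Szegedy \cite{es}.

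A \emph{hypergraphon} is a symmetric Borel function $U:\Omega_r\to[0,1]$ that does not depend on the top coordinate. Let $Q^U\in\DS$ be the law of the hypergraph in which, given $\xi$, each edge $\bi$ is present independently with probability $U(\xi_\bi)$. For $r=2$, hypergraphons are graphons.

\begin{prop}\label{top}
If $P$ is the law of an exchangeable $r$-uniform hypergraph, then
\[
I_r(Q)=\inf\Big\{\frac1{r!}\int_{\Omega_r}h(U\,|\,V):\ Q^U=Q,\ Q^V\in\ZZ_r\Big\},
\]
and the infimum is attained when it is finite.
\end{prop}
\begin{proof}
Let $z$ be the top coordinate. All laws in $\ZZ_r$ are carried by hypergraphs. So if $\tau=(f,g)$ is an $r$-tilt with $R^\tau\in\ZZ_r$, we may take $f$ to be symmetric. Put $V=\int f\,dz$ and $U=\int fg\,dz$. Then $R^\tau=Q^V$ and $Q^\tau=Q^U$. Also $h(U|V)\le\int g\log g\,dz$, because relative entropy does not increase under the map $z\mapsto f$.

Conversely, let $U,V$ be given with $\int h(U|V)<\infty$. Put $f=\mathbf 1_{\{z<V\}}$. Let $g=U/V$ where $z<V$, and $g=(1-U)/(1-V)$ elsewhere. This is an $r$-tilt with $R^\tau=Q^V$, $Q^\tau=Q^U$ and $\int g\log g=\int h(U|V)$. Attainment follows from Lemma \ref{lsc}.
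\end{proof}

\subsection{Proof of Theorem \ref{graphs}}
For $r=2$, the map $\widetilde U\mapsto Q^U$ is a homeomorphism from $(\mmm,\delta_\square)$ onto the set of laws in $\DS$ carried by graphs \cite{bclsv,dj}. It sends a finite graph to its empirical law. By Theorem \ref{main}(a) and Proposition \ref{top}, it suffices to identify $\ZZ_2$ with $\RR$.

By Theorem \ref{main}(c), $\ZZ_2$ is the closure of the laws $Q^\tau$, where $\tau=(f,g)$ is a $1$-tilt of finite cost and $R^\tau\in\supp\pi$. For such a tilt, let $W=\int f\,dz$ and $d\mu=g(x)\,dx$. Then $R^\tau=Q^W$ and $Q^\tau=Q^{W_\mu}$. Every $W$ with $\widetilde W\in\supp\pi$ arises in this way, together with every bounded density $g$. Bounded densities are dense in total variation among all densities. Hence $\ZZ_2$ corresponds to $\RR$. \qed

\smallskip
In \eqref{Rdef} one may use a single representative of each class $\widetilde W$. Indeed, suppose $d_\square(W^{\sigma_j},W')\to0$ and $\mu$ has density at most $K$. Then
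\[
\delta_\square\big((W^{\sigma_j})_\mu,W'_\mu\big)\le K^2d_\square(W^{\sigma_j},W')\to0,
\]
and $(W^{\sigma_j})_\mu$ is equivalent to $W_{\mu\circ\sigma_j^{-1}}$.

\subsection{Independent entries and noncompact alphabets}
Suppose that the $r$-subsets of $\nn$ carry i.i.d.\ weights. Changing one weight changes $L_n(\psi_i)$ by $O(n^{-r})$. By the bounded differences inequality, $P(d(L_n,P)\ge\ep)\le e^{-c(\ep)n^r}$ for large $n$, with $c(\ep)>0$. Lemma \ref{free}(b) therefore gives $\ZZ_r=\{P\}$. In particular, the Erd\H{o}s--R\'enyi hypergraph obeys an LDP in the full space of hypergraph limits, with rate function
\[
I_r(Q)=\min\Big\{\frac1{r!}\int h(U\,|\,p):\ Q^U=Q\Big\}.
\]

Theorem \ref{main} also shows exactly when the alphabet need not be compact. Let $P$ be exchangeable with values in a Polish space $A_0$. Embed $A_0$ topologically in a compact metric space $A$, and take $a_0\in A_0$. Let $\DS_0\subseteq\DS$ consist of the laws of $A_0$-valued arrays.

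\begin{prop}
Let $1\le k\le r$. Then $L_n$ obeys an LDP on $\DS_0$, with speed $n^k$ and a rate function with compact level sets, if and only if $\ZZ_k\subseteq\DS_0$. In that case the rate function is $I_k$.
\end{prop}
\begin{proof}
If $\ZZ_k\subseteq\DS_0$, then $\{I_k<\infty\}\subseteq\DS_0$, because $Q^\tau_N\ll R^\tau_N$. So the LDP restricts to $\DS_0$ \cite[Lemma 4.1.5]{dembo}. Conversely, apply the contraction principle to the inclusion $\DS_0\to\DS$. By uniqueness of rate functions, $I_k=\infty$ outside $\DS_0$, while $I_k=0$ on $\ZZ_k$.
\end{proof}

For i.i.d.\ weights the condition always holds. The case $r=1$ is Sanov's theorem. The case $r=2$ gives, in the topology of sampling, the extension to Polish weights anticipated in \cite{dz}.

\subsection{Tails of subgraph counts}
Let $P\in\EX$ be arbitrary, and let $\Phi$ be a continuous real function on $\DS$, such as a subgraph density or its negative. Put
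\[
t_k=\max_{\ZZ_k}\Phi,\qquad \phi_k(t)=\inf\{I_k(Q):\ \Phi(Q)\ge t\}.
\]
The thresholds $t_1\le\cdots\le t_{r+1}$ mark the changes in the order of the tail.

\begin{thm}\label{tails}
Let $p_n(t)=P(\Phi(L_n)\ge t)$. If $t<t_1$, then $\liminf p_n(t)>0$. If $t>t_{r+1}$, then $p_n(t)=0$ for large $n$. If $t_k<t<t_{k+1}$, then
\[
0<\phi_k(t)\le\liminf_{n\to\infty}\frac{-\log p_n(t)}{n^k}\le\limsup_{n\to\infty}\frac{-\log p_n(t)}{n^k}\le\phi_k(t+)<\infty.
\]
In particular, the limit exists and equals $\phi_k(t)$ for all but countably many $t\in(t_k,t_{k+1})$.
\end{thm}
\begin{proof}
The first two claims follow from Lemma \ref{free}(b) and Theorem \ref{main}(b). If $t>t_k$, the compact set $\{\Phi\ge t\}$ misses $\{I_k=0\}$, so $\phi_k(t)>0$. If $t<t_{k+1}$, the open set $\{\Phi>t\}$ meets $\{I_k<\infty\}$ by Theorem \ref{main}(c), so $\phi_k(t+)<\infty$. Apply Theorem \ref{main}(a) to these two sets. The last claim holds because $\phi_k$ is monotone.
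\end{proof}

All $r$ ranges can occur in a single hypergraph. For $1\le j\le r$, declare each $j$-set open independently with probability $p_j\in(0,1)$. Let an $r$-set be an edge if all its nonempty subsets are open, and let $\Phi$ be the edge density. Then
\[
t_k=\prod_{j=k}^rp_j^{\binom rj}.
\]
Indeed, making all sets of size less than $k$ open gives a law in $\ZZ_k$ with this density. For $k\le r$, monotonicity and bounded differences show that exceeding this density by a constant has probability at most $e^{-cn^k}$, so Lemma \ref{free}(b) gives the reverse inequality.

For triangles in $G(n,p)$ the tail rate is continuous \cite[Section 4]{cv}. In general, the exceptional values in Theorem \ref{tails} cannot be removed, even for triangles. Let $W$ be the complete tripartite graphon on the first three quarters of $[0,1]$, equal to $1/2$ on the square of the last quarter, and zero elsewhere. Let $\Phi$ be the homomorphism density of triangles, and $t=2/9$. Here $t_1<t=t_2<t_3$. If $3$ divides $n$, a balanced complete tripartite graph shows that $p_n(t)\ge4^{-n}$. Suppose instead that $3$ does not divide $n$, and that $bn$ vertices fall in the last quarter and span the graph $G'$. Then
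\[
\Phi(G_n)\le\tfrac29(1-b)^3+b^3\Phi(G'),
\]
with strict inequality if $b=0$. Since $1-(1-b)^3\ge b$, the event $\Phi(G_n)\ge2/9$ forces $b^2\Phi(G')\ge2/9$. So $G'$ is a copy of $G(bn,1/2)$ with $b^2\ge2/9$ and triangle density at least $2/9>1/8$, and $p_n(t)\le e^{-cn^2}$ for large $n$. Thus $n^{-2}\log p_n(t)$ has no limit.

\subsection{Open questions}
Three problems are not addressed here. The first is to characterize the closed subsets of $\mmm$ that occur as $\RR$; by \eqref{graphrate}, this would classify all the rate functions at speed $n^2$. The second is to find conditions on $W$ under which $\phi_2$ is continuous, and to describe its minimizers. The third is to find the analogue of Theorem \ref{tails} for the sparse graphs $G(n,\rho_nW)$ with $\rho_n\to0$, where the costs of moving vertices and of adding edges can be of the same order.

\begin{thebibliography}{99}
\bibitem{aldous} D.~J. Aldous, Representations for partially exchangeable arrays of random variables, \emph{J. Multivariate Anal.} 11 (1981), 581--598.
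\bibitem{austin} T. Austin, On exchangeable random variables and the statistics of large graphs and hypergraphs, \emph{Probab. Surv.} 5 (2008), 80--145.
\bibitem{bgk} M. Berta, L. Gavalakis and I. Kontoyiannis, A third information-theoretic approach to finite de Finetti theorems, arXiv:2304.05360.
\bibitem{bcgps} C. Borgs, J. Chayes, J. Gaudio, S. Petti and S. Sen, A large deviation principle for block models, arXiv:2007.14508.
\bibitem{bclsv} C. Borgs, J. Chayes, L. Lov\'asz, V.~T. S\'os and K. Vesztergombi, Convergent sequences of dense graphs I, \emph{Adv. Math.} 219 (2008), 1801--1851.
\bibitem{cv} S. Chatterjee and S.~R.~S. Varadhan, The large deviation principle for the Erd\H{o}s--R\'enyi random graph, \emph{European J. Combin.} 32 (2011), 1000--1017.
\bibitem{cdp} N.~A. Cook, A. Dembo and H.~T. Pham, Regularity method and large deviation principles for the Erd\H{o}s--R\'enyi hypergraph, arXiv:2102.09100.
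\bibitem{dembo} A. Dembo and O. Zeitouni, \emph{Large Deviations Techniques and Applications}, 2nd ed., Springer, 1998.
\bibitem{ds} S. Dhara and S. Sen, Large deviation for uniform graphs with given degrees, \emph{Ann. Appl. Probab.} 32 (2022).
\bibitem{df} P. Diaconis and D. Freedman, Finite exchangeable sequences, \emph{Ann. Probab.} 8 (1980), 745--764.
\bibitem{dj} P. Diaconis and S. Janson, Graph limits and exchangeable random graphs, \emph{Rend. Mat. Appl.} 28 (2008), 33--61.
\bibitem{dinz} I.~H. Dinwoodie and S.~L. Zabell, Large deviations for exchangeable random vectors, \emph{Ann. Probab.} 20 (1992), 1147--1166.
\bibitem{dz} P. Dionigi and G. Zucal, Large deviations for probability graphons, arXiv:2509.14204.
\bibitem{es} G. Elek and B. Szegedy, A measure-theoretic approach to the theory of dense hypergraphs, \emph{Adv. Math.} 231 (2012), 1731--1772.
\bibitem{gowers} W.~T. Gowers, Hypergraph regularity and the multidimensional Szemer\'edi theorem, \emph{Ann. of Math.} 166 (2007), 897--946.
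\bibitem{gp} J. Greb\'ik and O. Pikhurko, Large deviation principles for graphon sampling, arXiv:2311.06531.
\bibitem{hoover} D.~N. Hoover, Relations on probability spaces and arrays of random variables, preprint, Institute for Advanced Study, 1979.
\bibitem{jkr} V. Jain, F. Koehler and A. Risteski, Mean-field approximation, convex hierarchies, and the optimality of correlation rounding: a unified perspective, \emph{Proc. STOC}, 2019.
\bibitem{kallenberg} O. Kallenberg, \emph{Probabilistic Symmetries and Invariance Principles}, Springer, 2005.
\bibitem{lz} E. Lubetzky and Y. Zhao, On replica symmetry of large deviations in random graphs, \emph{Random Structures Algorithms} 47 (2015), 109--146.
\bibitem{markering} M. Markering, The large deviation principle for inhomogeneous Erd\H{o}s--R\'enyi random graphs, \emph{J. Theoret. Probab.} 36 (2023).
\bibitem{montanari} A. Montanari, Estimating random variables from random sparse observations, \emph{European Trans. Telecommun.} 19 (2008).
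\bibitem{rt} P. Raghavendra and N. Tan, Approximating CSPs with global cardinality constraints using SDP hierarchies, \emph{Proc. SODA}, 2012.
\bibitem{wu} L. Wu, Large deviation principle for exchangeable sequences: necessary and sufficient condition, \emph{J. Theoret. Probab.} 17 (2004).
\end{thebibliography}

\end{document}
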